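# The area of Feigenbaum Julia sets: random combinatorics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider infinitely renormalizable quadratic polynomials whose combinatorics are drawn at random from finitely many primitive types. We prove that

- the ratio of the landing and escaping probabilities has an almost sure exponential growth rate, which depends continuously on the law of the combinatorics;
- the Julia set has positive area precisely when this rate is positive;
- an independent mixture of a lean type and a black hole type has hyperbolic dimension two, whether or not the area is positive.

This proves a conjecture of Avila and Lyubich on probabilistically balanced maps, which goes back to a suggestion of Yoccoz.

## 1. Introduction

A nowhere dense Julia set can be large in two senses: it can have full Hausdorff dimension, or it can have positive area. For infinitely renormalizable quadratic polynomials both properties are governed by the traffic of orbits between the renormalization levels.

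Such a polynomial $f$ is described by its combinatorics, a sequence $\omega=(\omega_0,\omega_1,\dots)$ of small copies of the Mandelbrot set. Throughout, the copies belong to a finite family $\mathcal M$ of maximal primitive copies. Two numbers are attached to level $n$ (precise definitions are in Section 2):

1. the *landing probability* $\eta_n$, which is the proportion of points whose orbit enters the domain of the $n$-th renormalization;
2. the *escaping probability* $\xi_n$, which is the proportion of points in the fundamental annulus of that domain whose orbit never comes back to the domain.

Avila and Lyubich [AL1] proved a trichotomy for *periodic* $\omega$. In the *lean* case $\eta_n/\xi_n\to0$ exponentially and the Julia set $J(f)$ has dimension less than two. In the *black hole* case $\eta_n/\xi_n\to\infty$ exponentially and $J(f)$ has positive area. In the *balanced* case $\eta_n$ and $\xi_n$ are comparable, and $J(f)$ has zero area and dimension two. We call a copy lean, or a black hole, if the corresponding constant sequence is. Both kinds exist [AL1], [AL2], but no periodic balanced example is known.

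The closing discussion of [AL2] proposes, following Yoccoz, to mix a lean copy and a black hole copy independently, with probabilities depending on a parameter $p$. It is conjectured there that $\frac1n\log(\eta_n/\xi_n)$ converges almost surely to a constant which is continuous in $p$. The constant would then vanish at some $p_*$, and typical maps at $p_*$ are called *probabilistically balanced*. We prove this conjecture, for arbitrary ergodic measures.

**Main Theorem.** *There is a continuous affine function $\chi$ on the space of shift invariant probability measures on $\mathcal M^{\mathbb N}$ with the following property. If $\mu$ is ergodic, then for $\mu$-almost every $\omega$ the polynomial $f$ with combinatorics $\omega$ satisfies:*

1. $\frac1n\log(\eta_n/\xi_n)\to\chi(\mu)$;
2. *$J(f)$ has positive area if and only if $\chi(\mu)>0$;*
3. *if $\chi(\mu)=0$, then $J(f)$ has hyperbolic dimension two.*

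The hyperbolic dimension is the supremum of the Hausdorff dimensions of the compact invariant expanding sets. All our results hold equally for the quadratic-like maps in the renormalization horseshoe, which is where the conjecture was stated.

Now let $\mathcal M=\{M_-,M_+\}$, with $M_-$ lean and $M_+$ a black hole. Let $\mu_p$ be the Bernoulli measure giving probability $p$ to $M_+$, and put $\chi_p=\chi(\mu_p)$.

**Corollary.** *The function $\chi_p$ is continuous and $\chi_0<0<\chi_1$, so it vanishes at some $p_*\in(0,1)$. For every $0<p<1$, the Julia set has hyperbolic dimension two $\mu_p$-almost surely.*

We can also describe the fluctuations.

**Fluctuation Theorem.** *For $0<p<1$ there is $v_p\ge0$ such that, under $\mu_p$, the process*
$$t\mapsto n^{-1/2}\big(\log(\eta_{\lfloor nt\rfloor}/\xi_{\lfloor nt\rfloor})-\chi_p\,nt\big),\qquad 0\le t\le1,$$
*converges in law to $v_p$ times Brownian motion. If $\chi_p=0$, then $n^{-1/2}\log\eta_n$ and $n^{-1/2}\log\xi_n$ both converge in law to $-v_p|Z|$, with $Z$ standard normal. The same holds if $M_\pm$ are replaced by their $N$-fold self-tunings, and for large $N$ one then has $v_p>0$ at every zero of $\chi_p$.*

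Our method leaves two points open.

**Question.** *Is $p_*$ unique? Is $v_p>0$ for every pair $M_\pm$?*

### 1.1 Remarks on the Main Theorem and its proof

The first Julia sets of positive area were found by Buff and Chéritat [BC], and the first of bounded type in [AL2]. Dudko and Sutherland [DS] showed that the period doubling map is lean. A model of the periodic trichotomy for interval maps is studied in [GJK].

For non-periodic combinatorics, the closest earlier result is [AL1, Theorem B]. It constructs, by interpolation, some maps with zero area and dimension two in any horseshoe containing both a positive area and a zero area map. By the Corollary this behaviour is almost sure for each $p\in(0,1)$ with $\chi_p\le0$.

For periodic combinatorics, positive area forces hyperbolic dimension less than two [AL1, Theorem D]. Taking $p$ close to $1$, we see that this fails for bounded combinatorics in general.

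A periodic balanced map would have $\eta_n$ and $\xi_n$ of order $1/n$. When $v_{p_*}>0$, the logarithms of these probabilities are instead of order $-\sqrt n$. Thus probabilistically balanced maps resemble Sinai's walk in a random environment [Si] rather than simple random walk. Part 2 of the Main Theorem is the analogue of Solomon's criterion [So].

The technique of treating an induced Markov map with bounded distortion as a random walk on the levels is due to Bruin, Keller, Nowicki and van Strien [BKNS], and in the present setting to [AL1]. The proof has three steps.

- We show that, on composing two ranges of levels, $\eta$ and $\xi$ acquire the same correction factor. Hence $\log(\eta/\xi)$ is additive up to a bounded error. Related inequalities for Poincaré series appear in [AL1, §4].
- We show by shadowing that, over $n$ levels, $\log(\eta/\xi)$ is determined by the corresponding $n$ symbols up to $O(\log n)$.
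- We prove limit theorems for such almost additive functions of words, and insert them into the formula $\operatorname{area}J(f)\asymp(\sum_n\xi_n/\eta_n)^{-1}$.

## 2. Geometric properties of Feigenbaum maps

Unless otherwise indicated, constants depend only on $\mathcal M$. We write $a\lesssim b$ for $a\le Cb$, and $a\asymp b$ if also $b\lesssim a$. The area of $X$ is $|X|$.

Quadratic-like germs are normalized as $F(z)=F(0)+z^2+O(z^3)$. Let $\mathcal F$ be the closure of the set of renormalizations $R^nf$, $n\ge0$, of polynomials with combinatorics in $\mathcal M^{\mathbb N}$. By Kahn's a priori bounds [K], $\mathcal F$ is compact. Each $F\in\mathcal F$ is infinitely renormalizable, with combinatorics $\omega(F)\in\mathcal M^{\mathbb N}$.

Let $F_n=F^{q_n}$ be the $n$-th pre-renormalization and $J_n$ its Julia set. Then $F_n(z)=\lambda_nR^nF(z/\lambda_n)$ with $\lambda_n=2/F_n''(0)$. Put $r_n=|\lambda_n|$. Let $P$ be the postcritical set, and call the sets $P\cap F^j(J_n)$ *clusters* of level $n$.

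**Proposition 2.1.** *There are $\theta<1$ and quadratic-like restrictions $F_n:W_n^1\to W_n^0\subset W_0^0$ such that, with $W_n^s=F_n^{-s}(W_n^0)$, the following hold.*

(a) *$\operatorname{diam}W_n^0\asymp\operatorname{diam}J_n\asymp r_n\asymp r_{n+1}$ and $r_{m+n}\lesssim\theta^nr_m$. The domain $W_n^0$ is disjoint from $F^j(J_n)$ for $0<j<q_n$.*

(b) *$\operatorname{dist}(W_n^{s+1},\partial W_n^s)\ge c_sr_n$, and $W_n^s$ lies within $\epsilon_sr_n$ of $J_n$, where $c_s>0$ and $\epsilon_s\to0$.*

(c) *$P$ is a minimal Cantor set containing $0$. The diameter of a cluster of level $n$ is $O(\theta^n)$, is comparable to that of its parent, and is at most a constant times its distance from the rest of $P$. The central cluster has diameter $\asymp r_n$.*

(d) *The filled Julia set of $F$ is nowhere dense and depends continuously on $F\in\mathcal F$. Almost every orbit in it accumulates at $0$.*

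*Proof.* These are standard consequences of a priori bounds; see [M2] and [AL1, §2]. Primitivity is used in (a). The little Julia sets of one renormalization are disjoint, hence uniformly separated by compactness, and one shrinks $W_n^0$ by a bounded number of pull-backs. For (d), almost every orbit in the Julia set converges to $P$ [M1, Theorem 3.9], and $P$ is minimal. ∎

A *pull-back* of a domain is a component of its preimage under an iterate of $F$. Suppose that $F^t(z)\in W_n^0$, and pull $W_n^0$ back along the orbit of $z$. If the pull-back at a time $i<t$ meets $J_n$, then by (a) it is one of the $W_n^j$, and the pull-back at time $t-q_n$ is $W_n^1$.

If this never happens, we call the inverse branch $\psi$ of $F^t$ *non-central*. The maps $F^i\circ\psi$, $0\le i<t$, are then univalent on $W_n^0$ and omit $J_n$. By the Koebe theorem there is $\Lambda$ such that
$$|\psi'|\text{ and }|F^i\circ\psi|\ (0\le i<t)\text{ vary by a factor at most }\Lambda\text{ on }W_n^2. \tag{2.1}$$
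Moreover $\operatorname{diam}\psi(W_n^2)\lesssim\operatorname{dist}(\psi(W_n^2),J_n)$.

A domain is *nice* if each of its pull-backs is contained in it or disjoint from it. Nice renormalization domains were constructed in [AL1, Appendix A]. We include a short argument, following Rivera-Letelier [RL].

**Proposition 2.2.** *There is $s_0$ such that for all $F$ and $n$ there is a nice domain $V_n$ with $W_n^{s_0}\subset V_n\subset W_n^2$.*

*Proof.* Drop the index $n$ from $W$. A pull-back of $W^2$ is either some $W^j$, or is contained in $\psi(W^2)$ for a non-central $\psi$. So by (b), for large $s$, every pull-back of $W^2$ meeting $\overline{W^s}$ lies in $W^2$.

Let $N_j$ be the component of $\bigcup_{t\le j}F^{-t}(W^s)$ containing $0$. We show by induction that $N_j\subset W^2$. Join a point of $N_j\setminus W^s$ to $\partial W^s$ by a path $\gamma\subset N_j\setminus W^s$. Let $t\ge1$ be minimal such that $F^t(\gamma)$ meets $W^s$. Then $F^t(\gamma)\subset N_{j-t}\subset W^2$. So $\gamma$ lies in a pull-back of $W^2$ meeting $\overline{W^s}$, and $\gamma\subset W^2$.

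The domain $V_n=\bigcup N_j$ is a component of a backward invariant open set, and is therefore nice. ∎

Put $U_n=F_n^{-1}(V_n)\subset V_n$ and $A_n=V_n\setminus U_n\subset W_n^2\setminus W_n^{s_0+1}$. From now on $F_n$ is regarded as a map $U_n\to V_n$. An $F_n$-orbit outside $J_n$ ends in $A_n$, at its *exit point*.

Boundedly many preimages of $A_n$ cover $W_n^{s_0}\setminus W_n^{s_0+1}$, so $|A_n|\asymp r_n^2$. For $0<j<q_n$, the set $F^j(U_n)$ lies in a pull-back of $V_n$ containing another little Julia set, so it is disjoint from $V_n$. Thus $F_n$ is the first return map on $U_n$.

Choose $\kappa>0$ and $k$ such that $B(0,\kappa r_m)\subset U_m$, and $W_n^0\subset U_m$ whenever $n\ge m+k$. For $n\ge m+k$ define
$$X_{m,n}=\{z\in V_m:\text{the }F_m\text{-orbit of }z\text{ meets }V_n\},\qquad\eta_{m,n}=|X_{m,n}|/|V_m|,$$
$$Y_{m,n}=\{z\in A_n:\text{the }F_m\text{-orbit of }z\text{ never returns to }V_n\},\qquad\xi_{m,n}=|Y_{m,n}|/|A_n|.$$
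For $m\le n<m+k$ put $\eta_{m,n}=\xi_{m,n}=1$. Finally, $\eta_n=\eta_{0,n}$ and $\xi_n=\xi_{0,n}$. We shall see that the choice of domains affects these numbers only by bounded factors.

We also need the hyperbolicity of renormalization, in the following form. Here $\sigma$ is the shift.

**Proposition 2.3.**

(a) *Maps in $\mathcal F$ with the same combinatorics are hybrid equivalent.*

(b) *To each $\hat\omega\in\mathcal M^{\mathbb Z}$ corresponds $F_{\hat\omega}\in\mathcal F$ with combinatorics $(\omega_0,\omega_1,\dots)$, such that $RF_{\hat\omega}=F_{\sigma\hat\omega}$.*

(c) *There are $\rho>0$ and $\theta<1$ with the following property. Let $F,G\in\mathcal F$, let $d$ be large, let $m,m'\ge d$, and suppose that $\omega_{m+i}(F)=\omega_{m'+i}(G)$ for $|i|\le d$. Then $R^mF$ and $R^{m'}G$ are defined on the $\rho$-neighbourhood of $J(R^mF)$, and differ there by $O(\theta^d)$.*

*Proof.* See [L] together with [K], and also [AL1, §2] and [DL]. For (c), uniform exponential contraction in hybrid classes [M2], [AL3] puts both maps exponentially close to points of the horseshoe $\{F_{\hat\omega}\}$ with the given symbols in $[-d,d]$. Two such points are exponentially close because the horseshoe is hyperbolic. ∎

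## 3. The estimates

For $z\in V_m$ let
$$\delta_m(z)=\inf_i|F_m^i(z)|,$$
the infimum being over the whole orbit in $V_m$. By Proposition 2.1(d), $J_m=\{\delta_m=0\}$ up to a null set. Put $Q_m(r)=|\{\delta_m<r\}|/r_m^2$.

### 3.1 Landing and exit branches

Let $n\ge m+k$. Suppose that an $F_m$-orbit enters $V_n$, either for the first time or after a preceding visit which was to $A_n$. The corresponding branch is non-central, since otherwise the preceding visit would have been to $U_n$. By niceness the images of $V_n$ under the first landing branches partition $X_{m,n}$. So (2.1) gives, for measurable $Z\subset V_n$,
$$|\{z\in V_m:\text{the first point of the orbit in }V_n\text{ lies in }Z\}|\asymp\eta_{m,n}\,r_m^2\,|Z|/r_n^2. \tag{3.1}$$

**Lemma 3.1.** *For $n\ge m$ we have $\eta_{m,n+1}\asymp\eta_{m,n}$. If $r\asymp r_n$, then $Q_m(r)\asymp\eta_{m,n}$.*

*Proof.* If $n-m$ is bounded, all these numbers are $\asymp1$. If $n,n'\ge m+k$ and $|n-n'|$ is bounded, apply (3.1) at level $n'$ with $Z=V_n\cap V_{n'}$. This gives $\eta_{m,n'}\lesssim\eta_{m,n}$.

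The lower bound for $Q_m(r)$ is (3.1) with $Z=V_n\cap B(0,r)$. For the upper bound, choose $n'$ with $n-n'$ bounded and $B(0,r)\subset V_{n'}$. Then $\{\delta_m<r\}\subset X_{m,n'}$. ∎

For $Z\subset A_m$ let $E_m(Z;a,b)$ be the set of $z\in V_m$ with $|z|<a$, $\delta_m(z)\ge b$ and exit point in $Z$.

**Lemma 3.2.** *After increasing $\Lambda$, we have for all $Z,Z'\subset A_m$*
$$|Z'|\cdot|E_m(Z;a,b)|\lesssim|Z|\cdot|E_m(Z';\Lambda a,b/\Lambda)|.$$
*In particular, the points with exit point in $Z$ form a set of area $\lesssim|Z|$.*

*Proof.* The area of $E_m(Z;a,b)$ is the integral over $x\in Z$ of $\sum|DF_m^t(y)|^{-2}$, where the sum runs over the backward orbits $y,\dots,F_m^t(y)=x$ satisfying the two constraints.

The set $W_m^2\setminus W_m^{s_0+1}$ is connected. So by Proposition 2.1(b), any $x,x'\in A_m$ are joined by a chain of boundedly many discs $B$ with $2B\subset W_m^0\setminus J_m$. Continuation along the chain matches the backward orbits of $x$ bijectively with those of $x'$. On each $2B$ the inverse branches are univalent and omit $0$. By the Koebe theorem, matched orbits have comparable derivatives, and their corresponding points have comparable moduli. Now integrate over $x\in Z$ and $x'\in Z'$. ∎

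### 3.2 Bounds at one level

The next lemma compares the two ways of leaving level $m$ for good: coming close to $0$, and escaping to level $l$.

**Lemma 3.3.** *Let $m\ge l+k$ and $0<r\le\kappa r_m$. Put $Q=Q_m(r)$ and $\xi=\xi_{l,m}$. Then*
$$|\{z\in V_m:\delta_l(z)<r\}|\asymp\frac{Q}{Q+\xi}\,r_m^2,\qquad|\{z\in V_m:\delta_l(z)\ge r\}|\asymp\frac{\xi}{Q+\xi}\,r_m^2.$$

*Proof.* If $z\in V_m$ has an exit point $x\notin Y_{l,m}$, let $T(z)$ be the first return of $x$ to $V_m$ under $F_l$. Let $\tilde Y$ be the set of points with exit point in $Y_{l,m}$. Then $|\tilde Y|\asymp\xi r_m^2$ by Lemma 3.2, and $T$ is defined on $V_m\setminus(J_m\cup\tilde Y)$.

By niceness, the domain of $T$ is a disjoint union of sets $D$, each mapped onto $V_m$. The inverse branches of all iterates of $T$ are non-central. So their distortion is uniformly bounded, and $\delta_m$ varies by a factor at most $\Lambda$ on each $D$. Points outside $V_m$ have modulus at least $r$. Therefore $\delta_l(z)<r$ if and only if $\delta_m(T^Nz)<r$ for some $N\ge0$.

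Call $D$ *shallow* if $\delta_m\ge r$ on $D$. Let $H$ be the complement in $V_m$ of the shallow sets. Up to a null set,
$$Y_{l,m}\cup\{\delta_m<r\}\ \subset\ H\ \subset\ \tilde Y\cup\{\delta_m<\Lambda r\}.$$
By Lemma 3.1, $|H|\asymp(Q+\xi)r_m^2$.

Let $a_N$ be the proportion of $z\in V_m$ for which $z,\dots,T^{N-1}z$ lie in shallow sets. By bounded distortion, those among them with $T^Nz\in Z$ have area $\asymp a_N|Z|$. Taking $Z=H$, we see that $a_N\to0$ and that $\sum_N a_N\asymp r_m^2/|H|$. Hence, for $Z\subset H$,
$$|\{z:\text{the first point of the }T\text{-orbit in }H\text{ lies in }Z\}|\asymp|Z|/(Q+\xi). \tag{3.2}$$

The two lower bounds follow by taking $Z=\{\delta_m<r\}$ and $Z=Y_{l,m}$.

If $\delta_l(z)<r$, the first point in $H$ satisfies $\delta_m<\Lambda r$. Otherwise it would be the last point of the $T$-orbit, and $\delta_m\ge r$ would hold along the whole orbit. This gives the first upper bound.

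For the second, define $H$ with $r/\Lambda$ in place of $r$. If $\delta_l(z)\ge r$, then the first point in this $H$ almost surely lies in $\tilde Y$. Apply (3.2) and Lemma 3.1. ∎

**Lemma 3.4.** *For $n\ge m$ we have $\xi_{m,n+1}\asymp\xi_{m,n}$. There is $L_0$ such that, for each fixed $L\ge L_0$,*
$$|\{z\in V_m:\ |z|<Lr_n,\ \delta_m(z)\ge r_n/L\}|\asymp\xi_{m,n}r_n^2.$$

*Proof.* For fixed $\epsilon\le\kappa$ and $n\ge m+k$, Lemma 3.3 applies with $Q\asymp1$ and gives
$$|\{z\in V_n:\delta_m(z)\ge\epsilon r_n\}|\asymp\xi_{m,n}r_n^2. \tag{3.3}$$

By Proposition 2.1(d) and compactness, $B(0,\epsilon r_j)$ contains a disc of definite relative size at a definite relative distance from $J_j$. So, by Proposition 2.1(b), there is $\epsilon'=\epsilon'(\epsilon)>0$ such that for all $j$
$$|E_j(A_j;\epsilon r_j,\epsilon'r_j)|\ge\epsilon'r_j^2.$$
Taking $j=m$ and using (3.3), we find that $\xi_{m,n}\asymp1$ when $n-m$ is bounded.

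Now let $j,n\ge m+k$ with $|j-n|$ bounded. By Lemma 3.2, the set $E_j(Y_{m,j};\Lambda\epsilon r_j,\epsilon'r_j/\Lambda)$ has area $\gtrsim\xi_{m,j}r_j^2$. For small $\epsilon$ it lies in $V_n$, and $\delta_m\gtrsim r_n$ on it. So (3.3) gives $\xi_{m,j}\lesssim\xi_{m,n}$.

For large $L$, the set in the statement contains $Y_{m,n}$ (or $A_m$, if $n<m+k$). This is the lower bound. For the upper bound, choose $j$ with $n-j$ bounded and $B(0,Lr_n)\subset V_j$, and apply (3.3) at level $j$. If there is no such $j\ge m+k$, then $n-m$ is bounded and there is nothing to prove. ∎

Define
$$S_{m,n}=\log(\eta_{m,n}/\xi_{m,n}),\qquad S_n=S_{0,n}.$$
Lemmas 3.1 and 3.4 show that $S_{m,n+1}-S_{m,n}=O(1)$, and that $\eta_{m,n},\xi_{m,n}\ge e^{-C(n-m+1)}$.

When $n-m$ is large, the sets appearing in these two lemmas depend only on the germ of $F_m$. Indeed, backward orbits of points near $0$ stay near $J_m$. Hence the choice of domains is immaterial up to constants, and
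$$S_{m,n}(F)=S_{n-m}(R^mF)+O(1). \tag{3.4}$$

### 3.3 Bounds across several levels

**Proposition 3.5.** *For $l\le m\le n$,*
$$\eta_{l,n}\asymp\frac{\eta_{l,m}\,\eta_{m,n}}{\xi_{l,m}+\eta_{m,n}},\qquad\xi_{l,n}\asymp\frac{\xi_{l,m}\,\xi_{m,n}}{\xi_{l,m}+\eta_{m,n}}.$$
*Consequently $S_{l,n}=S_{l,m}+S_{m,n}+O(1)$.*

*Proof.* If $n-m$ is bounded, this follows from Lemmas 3.1 and 3.4. So let $n-m$ be large, and suppose first that $m\ge l+k$. Put $L=\Lambda L_0$ and $r=r_n/L$. Then $Q_m(r)\asymp\eta_{m,n}$ and $Q_l(r)\asymp\eta_{l,n}$.

An orbit reaches $B(0,r)$ only after landing in $V_m$. So the first formula follows from (3.1) and Lemma 3.3.

For the second, let $Z=\{x\in A_m:\delta_l(x)\ge r\}$. Almost every point of $\{z\in V_m:\delta_l(z)\ge r\}$ has its exit point in $Z$, and this set contains $Z$. By Lemmas 3.2 and 3.3,
$$|Z|\asymp r_m^2\,\xi_{l,m}/(\xi_{l,m}+\eta_{m,n}).$$
Up to a null set, $\{|z|<Lr_n,\ \delta_l\ge r\}=E_m(Z;Lr_n,r)$. By Lemma 3.4 the left side has area $\asymp\xi_{l,n}r_n^2$. Comparing $Z$ with $A_m$ in both directions by Lemma 3.2, and using Lemma 3.4 again, we see that the right side has area $\asymp\xi_{m,n}r_n^2|Z|/r_m^2$. This is the second formula.

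If $m<l+k$, apply what we have proved to $(l,m+k,n)$ and to $(m,m+k,n)$. It gives $\eta_{l,n}\asymp\eta_{m,n}$ and $\xi_{l,n}\asymp\xi_{m,n}$, as required. ∎

The next formulas are those of a birth and death chain. The difference estimate in the proof is essentially [AL1, Lemma 4.1].

**Proposition 3.6.** *For $m\le n$,*
$$\frac1{\eta_{m,n}}\asymp\sum_{j=m}^ne^{-S_{m,j}},\qquad\frac{|J_m|}{r_m^2}\asymp\Big(\sum_{j\ge m}e^{-S_{m,j}}\Big)^{-1}.$$

*Proof.* Let $n\ge m+k$. The set of points of $V_n$ whose $F_m$-orbit avoids $V_{n+k}$ contains $Y_{m,n}$ and is contained in $\{\delta_m\ge\kappa r_{n+k}\}$. By (3.1) and (3.3),
$$\eta_{m,n}-\eta_{m,n+k}\asymp\eta_{m,n}\,\xi_{m,n}. \tag{3.5}$$
So $\eta_{m,n+k}^{-1}-\eta_{m,n}^{-1}\asymp e^{-S_{m,n}}$. Sum along an arithmetic progression, and use that $S_{m,j}$ has bounded increments. The second formula follows because $\bigcap_jX_{m,m+jk}=\{\delta_m=0\}$. ∎

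### 3.4 Dependence on the combinatorics

**Proposition 3.7.** *There is $K$ with the following property. Let $F,G\in\mathcal F$, $n\ge1$ and $m,m'\ge Kn$. If $\omega_{m+i}(F)=\omega_{m'+i}(G)$ for $|i|\le Kn$, then*
$$S_{m,m+n}(F)=S_{m',m'+n}(G)+O(1).$$

*Proof.* We may assume that $n$ is large. Rescale so that $F_m$ and $G_{m'}$ become $f=R^mF$ and $g=R^{m'}G$. Write $W^s$ for the rescaled $W_m^s$, write $P$ for the postcritical set of $f$, and put $r=r_{m+n}(F)/r_m(F)$. Below, $C$ denotes constants independent of $K$.

By Proposition 2.3(c), $f$ and $g$ differ by at most $\epsilon=C\theta^{Kn}$ on the $\rho$-neighbourhood of $J(f)$. Their first $n$ renormalizations are $O(\theta^{(K-1)n})$-close. So the formula for $\lambda_j$ shows that the corresponding ratio for $G$ is $\asymp r$.

The two Julia sets are close, and we take $\rho$ so small that this neighbourhood lies in the quadratic-like domains of both maps. Fix $s$ such that $W^s$ lies within $\rho/2$ of $J(f)$. By symmetry it suffices to bound $\eta$ and $\xi$ for $F$ by constant multiples of those for $G$.

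We use two sets of points $z$, each with a stopping time $t=t(z)$, and write $z_i=f^i(z)$.

- Choose a disc $D$ of radius $\asymp r$ such that $2D\subset V_{m+n}\setminus J_{m+n}$. Let $Z_1$ consist of the points whose first landing in $V_{m+n}$ is in $D$, and let $t$ be the landing time. By (3.1), $|Z_1|\asymp\eta_{m,m+n}$.
- Let $Z_2=\{|z|<L_0r,\ \delta_m\ge r/L_0\}$, and let $t$ be the time of the visit to $W^s\setminus W^{s+1}$, which exists almost everywhere. By Lemma 3.4, $|Z_2|\asymp\xi_{m,m+n}r^2$.

In both cases $z_i\in W^s$ and $|z_i|\ge cr$ for $i\le t$, and $\operatorname{dist}(z_t,P)\ge cr$. Also $|Z_1|,|Z_2|\ge e^{-Cn}$.

*Step 1: the orbits stay at distance at least $d=e^{-Cn}$ from $P$.* Pull $W^2_{m+N}$ back along the cycle of its little Julia set. By (2.1) and Proposition 2.1(c), the resulting pieces have diameter $O(\theta^N)$ and cover the $e^{-CN}$-neighbourhood of $P$. Take $N=O(n)$ so that their diameters are less than $cr$.

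An orbit which enters a piece remains in the pieces until it reaches the central one. It would therefore either enter $B(0,cr)$ or end within $cr$ of $P$. Both are excluded.

*Step 2: on at least half of each $Z_j$ we have $t\le t_*=e^{Cn}$.* Consider the Poincaré series
$$\Xi(x)=\sum_{i\ge0}\ \sum_{f^i(y)=x}|Df^i(y)|^{-2}.$$
Its integral over $A_m$ is at most $|V_m|$. By the Koebe theorem it varies by a bounded factor on each disc $B$ with $2B\subset W^0\setminus P$.

By Proposition 2.1(c), for every $a$ the components of the $a$-neighbourhood of $P$ have diameter $O(a)$. Walking around such components, one can double the distance to $P$ along a chain of boundedly many of these discs. Thus $O(n)$ discs join any point of $\Omega=\{x\in W^2:\operatorname{dist}(x,P)\ge d\}$ to $A_m$, and $\Xi\le e^{Cn}$ on $\Omega$. By Step 1,
$$\int_{Z_j}t\le\int_\Omega\Xi\le e^{Cn}.$$
Markov's inequality gives the claim. Discard the points with $t>t_*$.

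*Step 3: shadowing.* Choose $K$ so large that $\epsilon t_*^2d^{-5}$ is small. Let $\psi_{i,j}$ be the inverse branch of $f^{j-i}$ on $B(z_j,d)$ which sends $z_j$ to $z_i$. Its image is bounded, so $|\psi_{i,j}'|\le C/d$ on $B(z_j,d/2)$.

Put $w_t=z_t$. Going backwards, let $w_i$ be the fixed point in $B(z_i,d^2)$ of the contraction
$$w\mapsto\psi_{i,i+1}\big(w_{i+1}+f(w)-g(w)\big).$$
Then $g(w_i)=w_{i+1}$, and
$$|w_i-z_i|\le\sum_{j=i}^{t-1}\big|\psi_{i,j+1}(f(w_j))-\psi_{i,j+1}(w_{j+1})\big|\le Ct_*\epsilon/d.$$
This bound also justifies the next step of the induction. Since $|f'(z_i)|\gtrsim d$, we get $\frac12\le|Dg^t(w_0)/Df^t(z)|\le2$.

For fixed $t$, the map $h(z)=w_0$ is locally a branch of $g^{-t}\circ f^t$, so it distorts area by a bounded factor. It is also injective. Indeed, two $f$-orbits shadowed by the same $g$-orbit have the same endpoint, and then coincide by backward induction.

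Suppose now that $h(z)=h(z')$ with $t=t(z)<t(z')$. On $Z_1$ this would give $z'_t\in2D\subset V_{m+n}$, which is impossible. On $Z_2$ it gives $z'_t\notin W^{s+2}$, so $t(z')=t+1$. Thus $h$ is at most two-to-one, and $|h(Z_j)|\gtrsim|Z_j|$.

The $g$-orbits of points of $h(Z_1)$ come within $O(r)$ of $0$. Points of $h(Z_2)$ have modulus less than $2L_0r$, and their $g$-orbits stay $r/(2L_0)$ away from $0$ up to time $t$. They stay away afterwards too, since $w_t$ is at a definite distance from $J(g)$. Lemmas 3.1 and 3.4, applied to $G$, finish the proof. ∎

For each word $u\in\mathcal M^n$, choose a polynomial whose combinatorics begin with $u$, and let $\Psi(u)$ be its $S_n$. The outcome of this section is the following.

**Theorem 3.8.** *For all $F\in\mathcal F$, $m\ge0$ and $n\ge1$,*
$$S_{m,m+n}(F)=\Psi(\omega_m\cdots\omega_{m+n-1})+O(\log(n+1)), \tag{3.6}$$
*where $\omega=\omega(F)$. Moreover, there is $C_0$ such that for all non-empty words $u_i$, of lengths $|u_i|$,*
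$$\Big|\Psi(u_1\cdots u_j)-\sum_i\Psi(u_i)\Big|\le C_0\sum_i\log(|u_i|+1). \tag{3.7}$$

*Proof.* Cut the $n$ levels into $O(\log(n+1))$ intervals. Each should either have length one, or have distance from both ends at least $K$ times its length. Apply Proposition 3.7 on the intervals of the second kind, and Proposition 3.5 at the cuts. This gives (3.6). Then (3.7) follows from (3.6) and Proposition 3.5. ∎

## 4. The probabilistic argument

In this section $\Psi$ is any real function on words over a finite alphabet which satisfies (3.7). For an interval $I$ of integers, $\Psi(I)$ is its value on the subword of $\omega$ indexed by $I$, and $\Psi_n=\Psi([0,n))$. For functions with a bounded error in place of the logarithmic one, a central limit theorem is proved in [BH].

**Theorem 4.1.**

(a) *For every invariant measure $\mu$ the limit $\chi(\mu)=\lim\frac1n\int\Psi_n\,d\mu$ exists, and for every $L\ge1$*
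$$\Big|\chi(\mu)-\frac1L\int\Psi_L\,d\mu\Big|\le C_0\frac{\log(L+1)}L. \tag{4.1}$$
*In particular $\chi$ is continuous and affine. If $\mu$ is ergodic, then $\Psi_n/n\to\chi(\mu)$ almost everywhere.*

(b) *If $\mu$ is Bernoulli, then $(\Psi_{\lfloor nt\rfloor}-\chi(\mu)nt)/\sqrt n$, $0\le t\le1$, converges in law to $v$ times Brownian motion. Here $v$ differs from the standard deviation of $\Psi_1$ by at most an absolute constant times $C_0$.*

*Proof.* (a) Cut $[0,n)$ into blocks of length $L$ and two end pieces, and average (3.7) over the $L$ possible positions of the blocks. This gives
$$\Big|\Psi_n-\frac1L\sum_{i<n}\Psi_L\circ\sigma^i\Big|\le C_0\,n\,\frac{\log(L+1)}L+O_L(1).$$
Integrate, or apply Birkhoff's theorem, and let first $n$ and then $L$ tend to infinity. By (4.1), $\chi$ is a uniform limit of continuous affine functions.

(b) Put $\bar\Psi(I)=\Psi(I)-\mathbb E\Psi(I)$. For a dyadic interval $I$ of length $2^i$, $i\ge1$, with halves $I'$ and $I''$, put
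$$\Delta(I)=\bar\Psi(I)-\bar\Psi(I')-\bar\Psi(I'').$$
For fixed $i$ these variables are independent, centred and bounded by $4C_0i$.

Let $b_i=2^{-i/2}\|\bar\Psi([0,2^i))\|_2$. Since the two halves are independent, $|b_i-b_{i-1}|\le4C_0i\,2^{-i/2}$. So $b_i$ converges to a limit $v$, and $|v-b_0|$ has the stated bound.

Fix $j$. For an integer $t\le n$, decompose $[0,t)$ into maximal dyadic intervals, and subdivide those longer than $2^j$. By (3.7) and (4.1),
$$\Psi_t-\chi(\mu)t=\sum_{|I|=2^j}\bar\Psi(I)+\sum_{i>j}\sum_{|I|=2^i}\Delta(I)+O(\log^2n+2^j),$$
where $I$ ranges over the dyadic intervals contained in $[0,t)$.

By Doob's inequality, the maximum over $t\le n$ of the modulus of the double sum has $L^2$ norm $O(\sqrt n\sum_{i>j}i\,2^{-i/2})$. By Donsker's theorem the first sum, rescaled, converges to $b_j$ times Brownian motion. Let $n\to\infty$ and then $j\to\infty$. ∎

For the case of zero drift we need a version of a classical fact about cocycles; compare [At].

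**Lemma 4.2.** *Let $\sigma$ be ergodic, and let $s_n$ be measurable functions with $|s_{m+n}-s_m-s_n\circ\sigma^m|\le C$, where $C>0$. Suppose that $s_n/n\to\chi$ almost everywhere. If $s_n\to+\infty$ on a set of positive measure, then $\chi>0$.*

*Proof.* For some $N$, the set $E=\{s_n\ge2C\text{ for all }n\ge N\}$ has positive measure. Among the visits of a typical orbit to $E$ we can select times $t_1<t_2<\cdots$ with $t_{j+1}-t_j\ge N$ and $t_j=O(j)$. Then $s_{t_{j+1}}\ge s_{t_j}+C$, so $\chi>0$. ∎

## 5. Proof of the Main Theorem

We first show that a level which is hard to leave in either direction carries a large expanding set.

**Proposition 5.1.** *For $F\in\mathcal F$ and $m\ge k$, the hyperbolic dimension of $J(F)$ is at least $2-C\epsilon$, where $\epsilon=\xi_m+|J_m|/r_m^2$.*

*Proof.* We may assume that $\epsilon$ is small. Take the map $T$ from Lemma 3.3 with $l=0$. Finitely many of its domains $D$ cover all but a proportion $O(\epsilon)$ of $V_m$. Keep only these.

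By bounded distortion, the images of $V_m$ under the inverse branches $\psi$ of $T^N$ cover a proportion at least $(1-C\epsilon)^N$ of $V_m$. Each $D$ lies in $U_m$ or in $A_m$, so it misses a definite part of $V_m$. Using bounded distortion again, we get $|\psi'|\lesssim\alpha^N$ for a uniform $\alpha<1$. Hence, for $\beta<2$,
$$\sum_\psi|\psi'(0)|^\beta\gtrsim(1-C\epsilon)^N\alpha^{-(2-\beta)N}.$$
The right side tends to infinity if $2-\beta>C'\epsilon$.

The branches form a finite conformal iterated function system with the open set condition. By Bowen's formula its limit set has dimension at least $2-C'\epsilon$. Finitely many images of this set under $F$ form a compact invariant expanding set. ∎

*Proof of the Main Theorem.* Let $\chi$ be given by Theorem 4.1 for the function $\Psi$ of Theorem 3.8. Part 1 follows from (3.6), for every $F\in\mathcal F$ with typical combinatorics.

By Proposition 3.6,
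$$|J(F)|\asymp\Big(\sum_ne^{-S_n}\Big)^{-1}.$$
So the area is positive if $\chi(\mu)>0$.

Suppose that $\chi(\mu)\le0$, and extend $\mu$ to $\mathcal M^{\mathbb Z}$. By (3.4) and Proposition 3.7, $S_n(F_{\hat\omega})$ differs by $O(1)$ from a function $s_n(\hat\omega)$ of the symbols in $[-Kn,Kn]$. By (3.4) and Proposition 3.5, the functions $s_n$ satisfy the assumptions of Lemma 4.2.

So almost surely $S_n(F_{\hat\omega})$ does not tend to $+\infty$, the series diverges, and $|J(F_{\hat\omega})|=0$. Quasiconformal maps preserve null sets. By Proposition 2.3(a), the Julia set of every $F\in\mathcal F$ with the same combinatorics therefore has zero area. This proves part 2.

Finally let $\chi(\mu)=0$. Then $|J_m|=0$ for all $m$. If $\inf\xi_m>0$, then $\eta_n$ decays exponentially by (3.5), and so does $\eta_n/\xi_n$. This contradicts part 1. Hence $\inf\xi_m=0$, and part 3 follows from Proposition 5.1. ∎

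*Proof of the Corollary.* The measure $\mu_p$ depends continuously on $p$, so $\chi_p$ is continuous. Applied to the two constant sequences, parts 2 and 3 of the Main Theorem give $\chi_1>0$ and $\chi_0<0$.

Let $0<p<1$. Almost surely, for every $a$ there is $m\ge a+k$ such that the $a$ symbols before position $m$ are $M_+$ and the next $a$ symbols are $M_-$. By (3.6) and (4.1),
$$S_{m-a,m}=a\chi_1+O(\log a),\qquad S_{m,m+a}=a\chi_0+O(\log a).$$
Propositions 3.5 and 3.6 give
$$\xi_m=\eta_me^{-S_m}\lesssim e^{-S_{m-a,m}},\qquad|J_m|/r_m^2\lesssim e^{S_{m,m+a}}.$$
Both bounds tend to zero as $a\to\infty$. Apply Proposition 5.1. ∎

*Proof of the Fluctuation Theorem.* The convergence to Brownian motion follows from (3.6) and Theorem 4.1(b). By Proposition 3.6,
$$\log\eta_n=\min_{j\le n}S_j+O(\log n),\qquad\log\xi_n=\log\eta_n-S_n.$$
If $\chi_p=0$, then after division by $\sqrt n$ these converge in law to $v_p\min_{[0,1]}B$ and $v_p(\min_{[0,1]}B-B_1)$, where $B$ is Brownian motion. Both have the law of $-v_p|Z|$.

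Passing to the $N$-fold self-tunings means using the words $M_-^N$ and $M_+^N$ as letters, and keeping only the levels divisible by $N$. On the new alphabet, $\Psi$ satisfies (3.7) with a constant $O(\log N)$, so the same arguments apply. By (4.1),
$$\Psi(M_-^N)=N\chi_0+O(\log N),\qquad\Psi(M_+^N)=N\chi_1+O(\log N),$$
where $\chi_0$ and $\chi_1$ refer to the original pair.

By Theorem 4.1 the new drift is $N(p\chi_1+(1-p)\chi_0)+O(\log N)$. For large $N$ its zeros therefore stay away from $0$ and $1$. The new value of $v_p$ is
$$N\sqrt{p(1-p)}\,(\chi_1-\chi_0)+O(\log N),$$
and this is positive at those zeros. ∎

## References

[At] G. Atkinson, Recurrence of co-cycles and random walks, *J. London Math. Soc.* 13 (1976).

[AL1] A. Avila, M. Lyubich, Hausdorff dimension and conformal measures of Feigenbaum Julia sets, *J. Amer. Math. Soc.* 21 (2008); arXiv:math/0408290.

[AL2] A. Avila, M. Lyubich, Lebesgue measure of Feigenbaum Julia sets, *Ann. of Math.* 195 (2022); arXiv:1504.02986.

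[AL3] A. Avila, M. Lyubich, The full renormalization horseshoe for unimodal maps of higher degree: exponential contraction along hybrid classes, *Publ. Math. IHÉS* 114 (2011).

[BH] M. Björklund, T. Hartnick, Biharmonic functions on groups and limit theorems for quasimorphisms along random walks, *Geom. Topol.* 15 (2011).

[BKNS] H. Bruin, G. Keller, T. Nowicki, S. van Strien, Wild Cantor attractors exist, *Ann. of Math.* 143 (1996).

[BC] X. Buff, A. Chéritat, Quadratic Julia sets with positive area, *Ann. of Math.* 176 (2012).

[DL] D. Dudko, M. Lyubich, MLC at Feigenbaum points, arXiv:2309.02107.

[DS] A. Dudko, S. Sutherland, On the Lebesgue measure of the Feigenbaum Julia set, *Invent. Math.* 221 (2020).

[GJK] M. Gröger, J. Jaerisch, M. Kesseböhmer, Dimension gap and phase transition for one-dimensional random walks with reflective boundary, arXiv:2601.05698.

[K] J. Kahn, A priori bounds for some infinitely renormalizable quadratics: I. Bounded primitive combinatorics, Stony Brook IMS preprint (2006).

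[L] M. Lyubich, Feigenbaum–Coullet–Tresser universality and Milnor's hairiness conjecture, *Ann. of Math.* 149 (1999).

[M1] C. McMullen, *Complex Dynamics and Renormalization*, Princeton University Press, 1994.

[M2] C. McMullen, *Renormalization and 3-Manifolds which Fiber over the Circle*, Princeton University Press, 1996.

[RL] J. Rivera-Letelier, A connecting lemma for rational maps satisfying a no-growth condition, *Ergodic Theory Dynam. Systems* 27 (2007).

[Si] Ya. Sinai, The limiting behavior of a one-dimensional random walk in a random medium, *Theory Probab. Appl.* 27 (1982).

[So] F. Solomon, Random walks in a random environment, *Ann. Probab.* 3 (1975).
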